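\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
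\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}

\title{Singular K\"ahler spaces with split tangent sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32J27, 32Q30, 14B05, 14E30, 32M25}
\keywords{klt singularity, split tangent sheaf, foliation, uniformisation}

\begin{document}

\begin{abstract}
We prove Beauville's splitting conjecture for compact K\"ahler spaces with klt singularities: if the tangent sheaf is the direct sum of two foliations, the space is the quotient of a product by a discrete group acting freely in codimension one. No assumption is made on the canonical class or on the leaves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $X$ be a normal complex space whose tangent sheaf splits, that is $T_X=V_1\oplus V_2$ with $V_1$ and $V_2$ non-zero. The structure theorems for the varieties produced by the minimal model program typically start from such a splitting and then have to turn it into a product. This second step has been carried out when the canonical class is trivial \cite{GKP16, Dru18, HP19}, for K\"ahler--Einstein $\Q$-Fano varieties \cite{DGP24}, and for varieties of Fano type \cite{Hor26}. These proofs depend on showing that the leaves are algebraic, which is false in general. We show that for klt spaces the step is always possible, whatever the canonical class and the leaves.

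\begin{theorem}\label{thm:main}
Let $X$ be a normal compact K\"ahler space of klt type (cf.\ Section \ref{section:notation}) such that $T_X=V_1\oplus V_2$, where $V_1$ and $V_2$ are integrable. Then there exist simply connected normal complex spaces $X_1, X_2$ and a subgroup $\Gamma\subset\Aut(X_1)\times\Aut(X_2)$, acting properly discontinuously and freely in codimension one on $X_1\times X_2$, such that
$$
X\simeq (X_1\times X_2)/\Gamma
$$
and $V_i$ lifts to $p_{X_i}^*T_{X_i}$ for $i=1,2$.
\end{theorem}

One cannot use the ordinary universal cover here: the singular Kummer surface $(E\times E)/\pm 1$ of an elliptic curve $E$ is simply connected and has split tangent sheaf. The group $\Gamma$ is a quotient of $\pi_1(X_\reg)$, so we obtain:

\begin{corollary}\label{cor:finite}
In the situation of Theorem \ref{thm:main}, assume that $\pi_1(X_\reg)$ is finite. Then a finite quasi-\'etale cover of $X$ is a product $X_1\times X_2$, compatibly with the splitting.
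\end{corollary}

Integrability is a necessary condition, and it can fail even on rationally connected klt varieties \cite[Ex.4.3]{Hor26}. It is automatic for a class of varieties which contains all projective minimal models:

\begin{corollary}\label{cor:psef}
Let $X$ be a normal projective variety with klt singularities such that $K_X$ is pseudoeffective. Then the conclusion of Theorem \ref{thm:main} holds for every splitting $T_X=V_1\oplus V_2$.
\end{corollary}

The assumption on the singularities cannot be relaxed to log canonical, see Example \ref{example:lc}.

\subsection{Background and strategy of proof}

For a compact K\"ahler manifold, Theorem \ref{thm:main} says that the universal cover is a product. This was conjectured by Beauville \cite{Bea00}. After many partial results, e.g.\ \cite{Dru00, BPT06, DPPT22}, it was recently proved by OpenAI \cite{OAI26a}. The companion paper \cite{OAI26b} proves H\"oring's conjecture \cite[Conj.1.5]{Hor26} on the integrability of the factors for rationally connected manifolds. For singular varieties, the closest result is the splitting theorem of Druel, Guenancia and P\u{a}un \cite[Thm.C]{DGP24}, which requires $X$ to be projective and the leaves to be algebraic. H\"oring \cite[Thm.1.1]{Hor26} established this algebraicity for varieties of Fano type.

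The proof in the smooth case uses two facts throughout: the splitting is locally a product, and the projections $T_X\to V_i$ are bounded for a K\"ahler metric. Neither is available at a singular point. Resolving does not help, since the projections can acquire poles along the exceptional divisors. This already happens for the Kummer surface.

To deal with the singularities we encode the splitting in a map. If $y,y'\in X_\reg$ are close, the local $V_2$-leaf through $y$ meets the local $V_1$-leaf through $y'$ in a single point $m(y,y')$. The map $m$ is defined near the diagonal of $X_\reg$, on a neighbourhood over which we have no control as we approach $X_{\mathrm{sing}}$. Our main tool is an extension theorem of Hartogs type for this situation. It does not involve foliations.

\begin{theorem}\label{thm:diagonal}
Let $(X,x)$ be a germ of klt type of dimension at least two. There exists a finite Galois quasi-\'etale cover $(X',x')\to(X,x)$ with the following property. Let $U\subset X'$ be any neighbourhood of $x'$, and let $h$ be a holomorphic function defined near the diagonal of $U_\reg\times U_\reg$. Then there is an element of $\sO_{X'\times X',(x',x')}$ that coincides with $h$ near $(y,y)$, for all $y\in U_\reg$ close to $x'$.
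\end{theorem}

For the proof we degenerate $X$ to a cone over a Koll\'ar component. The positivity of the tangent sheaf of varieties of Fano type \cite{Ou23, JLR25, Hor26} forces the leading term of $h$ to be a finite sum $\sum f_i(y)g_i(y')$. The underlying count of sections goes back to Hartshorne \cite{Har68}. Braun's theorem \cite{Bra21} controls the monodromy of the $f_i$ and $g_i$, and Gabrielov's theorem \cite{Gab73} brings us back from the cone to $X$.

Applied to $m$, Theorem \ref{thm:diagonal} provides $X$ with a canonical atlas of ramified charts which are products of singular spaces. In Section \ref{section:continuation} we continue these charts analytically. Here we follow the plan of \cite{OAI26a}: we fill in a bidisc from its two axes, and the area estimate in Lemma \ref{lemma:boundary} is the one of \cite[Sect.4]{OAI26a}. That paper then applies Ivashkovich's theorem \cite{Iva92} to maps from open subsets of $\C^2$ to $X$. In our case such a map can lie entirely in the singular locus, where it does not determine the chart. We therefore prove a continuity principle for the germs of charts themselves (Proposition \ref{prop:continuity}). We do not use the smooth case of Theorem \ref{thm:main}.

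\section{Notation and basic facts}\label{section:notation}

We follow \cite{KM98} for the singularities of pairs. The space $X$ is always connected. It is \emph{of klt type} if every point has a neighbourhood carrying an effective $\Q$-divisor $\Delta$ such that the resulting pair is klt. A subsheaf of $T_X$ is integrable if it is closed under the Lie bracket on $X_\reg$. We denote by $\D\subset\C$ the unit disc.

A \emph{quasi-\'etale cover} of a normal space or germ is a finite surjective map from a connected normal space or germ that is \'etale in codimension one. By purity it is \'etale over the smooth locus. Splittings of the tangent sheaf lift to such covers, and so does the property of being of klt type. For a normal germ $(X,x)$ we write $\pi(X,x):=\pi_1(U_\reg)$, where $U$ is the intersection of $X$ with a small ball around $x$. By the theorem of Grauert and Remmert, the quasi-\'etale covers of $(X,x)$ correspond to the subgroups of finite index in $\pi(X,x)$.

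\subsection{Degeneration to a cone}

\begin{definition}
A klt cone is a normal affine variety $C=\Spec R$, where $R=\bigoplus_{d\geq0}R_d$ and $R_0=\C$, such that the induced $\C^*$-action is faithful and $(C,\Delta_C)$ is klt for some invariant boundary $\Delta_C$.
\end{definition}

By \cite{Bra21} the group $\pi_1(C_\reg)$ is finite for every klt cone.

Let $(X,x)$ be a germ of klt type of dimension at least two. It has a plt blow-up $\mu:Y\to X$, with exceptional prime divisor $E=\mu^{-1}(x)$ such that $-E$ is $\mu$-ample \cite[Lemma 1]{Xu14}. Set $\fa_d:=\mu_*\sO_Y(-dE)$. Then $R=\bigoplus_{d \geq 0}\fa_d/\fa_{d+1}$ defines a klt cone $C$, cf.\ \cite[Sect.2.4]{LX20}. These references deal with algebraic germs. Their proofs use log resolutions, the relative minimal model program and relative vanishing, so they apply to analytic germs by \cite{Fuj22}.

Let $\sX$ be the analytic spectrum of the finitely generated $\sO_X$-algebra $\bigoplus_{d\in\Z}\fa_d\tau^{-d}$. It has a $\C^*$-action, an invariant map $\rho:\sX\to X$ and a flat map $\tau:\sX\to\C$ of weight $-1$. They satisfy
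\begin{equation}\label{eqn:rees}
\{\tau\neq0\}\simeq X\times\C^*,\qquad \{\tau=0\}\simeq C,\qquad \rho(C)=\{x\}.
\end{equation}
For $f\in\fa_d$ the function $\tau^{-d}\rho^*f$ is holomorphic, and its restriction to $C$ is the class of $f$ in $R_d$.

\begin{lemma}\label{lemma:curve}
Let $C=\Spec R$ be a klt cone of dimension at least two. Let $\C^*$ act on $M:=C_\reg\times\C$, with weight one on the second factor. Through a general point of $M$ there passes an invariant surface which is a principal $\C^*$-bundle over a smooth projective curve $B$, such that:
\begin{enumerate}[(a)]
\item the line bundle $A$ on $B$ of functions of weight one has positive degree;
\item the vector bundle $\sT$ on $B$ induced by the equivariant bundle $T_M$ is ample.
\end{enumerate}
In particular a non-zero homogeneous section of $\Sym^k\Omega_{C_\reg}$, $k\geq0$, has non-negative weight.
\end{lemma}

\begin{proof}
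The product $C\times\C$ is a klt cone, so $Q:=\Proj R[t]$ is of Fano type, cf.\ \cite[Prop.42]{Kol04} and \cite[Sect.2.4]{LX20}. The points with non-trivial stabiliser lie in a proper closed subset of $C\times\{0\}$. Hence $M\to Q$ is a principal $\C^*$-bundle over a smooth open subset $Q_0$ whose complement has codimension at least two.

By \cite[Prop.2.15]{Hor26}, every torsion-free quotient of $T_Q$ of positive rank has positive degree with respect to any polarisation. Let $B\subset Q_0$ be a general complete intersection curve of high degree. By the Mehta--Ramanathan theorem, $T_Q|_B$ is ample. The line bundle $A=\sO_Q(1)|_B$ has positive degree and therefore has no holomorphic connection. Thus the Atiyah sequence
$$
0\to\sO_B\to\sT\to T_Q|_B\to0
$$
does not split. A non-zero quotient bundle of $\sT$ of degree $\leq0$ would be isomorphic to $\sO_B$ and would split this sequence. So $\sT$ is ample.

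Finally, a non-zero section of $\Sym^k\Omega_{C_\reg}$ of weight $d$ gives a non-zero map $\Sym^k\sT\to A^{d}$ for a suitable $B$. Hence $d\geq0$.
\end{proof}

\subsection{Two analytic lemmas}

Let $\psi:P\to\sO_{Z,z}$ be a morphism of analytic local algebras, with $Z$ smooth. Its generic rank is the generic rank of the corresponding map of germs. One always has
$$
\text{generic rank}\ \leq\ \dim\widehat P/\ker\widehat\psi\ \leq\ \dim P/\ker\psi .
$$
Gabrielov's theorem \cite{Gab73, BCR21} says that if the first inequality is an equality, then so is the second.

\begin{lemma}\label{lemma:gabrielov}
Let $P\to\sO_{Z,z}$ be a morphism as above, of generic rank $e=\dim P$. Let $h_1,\ldots,h_l\in\sO_{Z,z}$ be such that $N:=\sum\widehat Ph_i$ is a unital subring of $\widehat\sO_{Z,z}$. Then $N\cap\sO_{Z,z}=\sum Ph_i$.
\end{lemma}

\begin{proof}
Let $h_0\in N\cap\sO_{Z,z}$, and define $\psi:P\{T_0,\ldots,T_l\}\to\sO_{Z,z}$ by $T_i\mapsto h_i-h_i(z)$. The domain $N$ is finite over $\widehat P$, so it is a complete local ring of dimension at most $e$. Thus $N$ is the image of $\widehat\psi$. The generic rank of $\psi$ is at least $e$. By Gabrielov's theorem both $N$ and the image $P'$ of $\psi$ have dimension $e$.

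The completion of the analytic domain $P'$ is a domain, so the surjection $\widehat{P'}\to N$ is an isomorphism. Therefore $P'/\fm_PP'=N/\fm_PN$ is spanned by $h_1,\ldots,h_l$. By the Weierstrass finiteness theorem these elements generate the $P$-module $P'$, which contains $h_0$.
\end{proof}

\begin{lemma}\label{lemma:bishop}
Let $(X,\omega_X)$ be a compact K\"ahler space, and let $f_k:\D\to X$ be holomorphic maps such that $\int_\D f_k^*\omega_X$ is bounded. Then there are a holomorphic map $g:\D\to X$ and a closed discrete set $\Sigma\subset\D$ such that a subsequence of $(f_k)$ converges to $g$ locally uniformly on $\D\setminus\Sigma$.
\end{lemma}

\begin{proof}
The graphs have bounded volume. By Bishop's theorem \cite{Bis64} a subsequence converges to an analytic $1$-cycle in $\D\times X$, which has degree one over $\D$. This cycle is the sum of the graph of a holomorphic map $g$ and of curves lying over a closed discrete set $\Sigma$. The convergence of the supports gives the statement.
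\end{proof}

\section{Local structure of spaces with split tangent sheaf}\label{section:local}

We first prove Theorem \ref{thm:diagonal}. We then use it to construct the charts that will be continued in Section \ref{section:continuation}.

\subsection{Functions along the diagonal}

For a connected manifold $M$, we denote by $\sA(M)$ the ring of germs of holomorphic functions along the diagonal of $M\times M$. An element of $\sA(M)$ is determined by its germ at any one point of the diagonal. For a normal germ $(X,x)$ we set
$$
\sA_{X,x}:=\varinjlim_{U\ni x}\sA(U_\reg).
$$
This is a domain containing $\sO_{X\times X,(x,x)}$. We start with the case of cones.

\begin{proposition}\label{prop:cone}
Let $C=\Spec R$ be a klt cone of dimension at least two. Let $\widetilde C=\Spec\widetilde R\to C$ be the finite cover defined by the universal cover of $C_\reg$. If $h\in\sA(C_\reg)$ is homogeneous for the diagonal $\C^*$-action, then its pull-back to $\widetilde C$ is the germ along the diagonal of an element of $\widetilde R\otimes_\C\widetilde R$.
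\end{proposition}

\begin{proof}
Let $d$ be the weight of $h$. We use the notation of Lemma \ref{lemma:curve} and regard $h$ as an element of $\sA(M)$.

{\em Step 1. The matrix of Taylor coefficients of $h$ has finite rank.}
Consider the equivariant vector bundle of differential operators of order at most $k$ on $M$, with its left $\sO_M$-module structure. It induces a bundle $\sD_k$ on $B$, which is filtered with graded pieces $\Sym^j\sT$ for $0\leq j\leq k$. In particular $\sD_k$ is nef. Applying one operator in each variable and restricting to the diagonal gives a pairing
$$
(\delta,\delta')\mapsto\big(\delta_y\,\delta'_{y'}\,h(y,y')\big)\big|_{y=y'}.
$$
It is $\sO_M$-bilinear and has weight $d$, so it defines a morphism $\sD_k\to\sD_k^*\otimes A^d$. The image $\sI_k$ has non-negative degree, since it is a quotient of $\sD_k$.

Fix a line bundle $L$ on $B$ whose degree is the genus of $B$. By Riemann--Roch,
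$$
\rk\sI_k\ \leq\ h^0(B,\sI_k\otimes L)\ \leq\ \sum_{j\geq0}h^0(B,\Sym^j\sT^*\otimes A^d\otimes L).
$$
The right-hand side does not depend on $k$, and it is finite because $\sT$ is ample. Let $c\in C_\reg$ be the projection of a point of $M$ lying over $B$. Expand $h=\sum h_{\alpha\beta}y^\alpha y'^\beta$ in coordinates centred at $c$. We have shown that the infinite matrix $(h_{\alpha\beta})$ has finite rank $r$. Thus near $(c,c)$ we can write
\begin{equation}\label{eqn:finite-rank}
h(y,y')=\sum_{i=1}^rf_i(y)g_i(y').
\end{equation}
Here the $f_i$ are linear combinations of the functions $\partial_{y'}^\beta h(\cdot,c)$ and the $g_i$ are linear combinations of the functions $\partial_y^\alpha h(c,\cdot)$. In particular they are holomorphic.

{\em Step 2. Continuation of the $f_i$ and $g_i$.}
A local expression \eqref{eqn:finite-rank} with at most $r$ terms exists if and only if $\det(h(y_i,y'_j))_{0\leq i,j\leq r}$ vanishes identically. By the identity theorem, such an expression exists near every point of the diagonal of $C_\reg$, with the same minimal $r$. The span of the $f_i$ is the span of the functions $h(\cdot,y')$. These spans therefore form a local system of finite rank contained in $\sO_{C_\reg}$. It is stable under the Euler vector field $\xi$, since $\xi_yh=d\cdot h-\xi_{y'}h$.

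The local system becomes trivial on the universal cover of $C_\reg$. By normality the $f_i$ extend to holomorphic functions on $\widetilde C$. They span a finite-dimensional space which is stable under $\xi$. The action of a finite cover of $\C^*$ lifts to $\widetilde C$ and makes $\widetilde R$ positively graded. So each $f_i$ is a finite sum of homogeneous functions and belongs to $\widetilde R$. The same holds for the $g_i$, and \eqref{eqn:finite-rank} persists along the diagonal of the universal cover.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $(X,x)$ be a germ of klt type of dimension $n\geq2$. Then $\sA_{X,x}$ is a finite module over $P:=\sO_{X\times X,(x,x)}$.
\end{proposition}

\begin{proof}
Consider the degeneration \eqref{eqn:rees}. Let $\sX_0\subset\sX$ be the open set where $\tau$ is smooth. It meets $C$ in $C_\reg$. Set $Z:=\sX_0\times_\C\sX_0$, with its map $\rho\times\rho$ to $X\times X$. Choose coordinates $(y,\tau)$ on $\sX_0$ near a point $c\in C_\reg$. They give coordinates $(y,u,\tau)$ on $Z$ near $z=(c,c)$, where $u=y'-y$.

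Let $h\in\sA_{X,x}$ be non-zero. Its pull-back to $Z$, which we still denote by $h$, is defined near the relative diagonal where $\tau\neq0$. There we write
$$
h=\sum_\alpha h_\alpha(y,\tau)\,u^\alpha .
$$

{\em Step 1. The function $h$ is holomorphic near $z$.}
The $k$-jet of $h$ along the diagonal is a section, over the smooth locus of $X$, of the coherent sheaf of principal parts of order $k$. It extends to the reflexive hull of this sheaf. So after multiplication by a non-zero element of $\sO_{X,x}$ it becomes the $k$-jet of an element of $P$. Hence each $h_\alpha$ is meromorphic, with poles at most along $\tau=0$.

Let $d_k\in\Z\cup\{\infty\}$ be the minimum of the orders along $\tau=0$ of the $h_\alpha$ with $|\alpha|\leq k$, and set $d_{-1}=\infty$. This is the order along the connected divisor $C_\reg$ of the relative $k$-jet of $h$, so it does not depend on $c$ or on the coordinates. The sequence $(d_k)$ is non-increasing.

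Suppose that $d_k<d_{k-1}$. Then the $k$-jet of $\tau^{-d_k}h$ restricts on $C_\reg$ to a non-zero jet whose $(k-1)$-jet vanishes. In other words it restricts to a non-zero section of $\Sym^k\Omega_{C_\reg}$. This section has weight $d_k$, because $h$ is invariant and $\tau$ has weight $-1$. By Lemma \ref{lemma:curve} we get $d_k\geq0$. It follows that all the $d_k$ are non-negative, so all the $h_\alpha$ are holomorphic.

On a compact set $\{|y|\leq\varepsilon,\ |\tau|=\varepsilon\}$, Cauchy's inequalities give $|h_\alpha|\leq K^{|\alpha|+1}$ for some constant $K$. By the maximum principle the same bound holds for $|\tau|\leq\varepsilon$. So the series converges near $z$.

{\em Step 2. Finite generation.}
By Step 1 we have an inclusion $\sA_{X,x}\subset\sO_{Z,z}$. Let $w(h)=\min_kd_k$ be the order of $h$ along $\tau=0$, and set
$$
\ini(h):=(\tau^{-w(h)}h)|_{\tau=0}\in\sA(C_\reg).
$$
This is homogeneous of weight $w(h)$, so it belongs to $\widetilde R\otimes\widetilde R$ by Proposition \ref{prop:cone}.

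Let $J_e\subset P$ be the ideal generated by the $\fa_i\otimes\fa_{e-i}$, $0\leq i\leq e$. Every non-zero homogeneous element of $R\otimes R$ of degree $e$ is the initial form of an element of $J_e$. So the initial forms of the elements of $\sA_{X,x}$ span a graded $R\otimes R$-submodule of $\widetilde R\otimes\widetilde R$. The latter is a finite $R\otimes R$-module, hence this submodule is generated by finitely many $\ini(h_1),\ldots,\ini(h_l)$.

Given $h\neq0$, we can therefore increase $w(h)$ by subtracting a combination $\sum s_ih_i$ with $s_i\in J_{w(h)-w(h_i)}$. The ideals $J_e$ tend to zero in the $\fm_P$-adic topology. By iteration we get
$$
\sA_{X,x}\subset\sum\widehat Ph_i\subset\widehat\sO_{Z,z}.
$$
In particular $\sum\widehat Ph_i$ contains $1$ and the products $h_ih_j$, so it is a subring. The map $Z\to X\times X$ has generic rank $2n$. Lemma \ref{lemma:gabrielov} now gives $\sA_{X,x}=\sum Ph_i$.
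\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
Let $(X',x')\to(X,x)$ be a Galois quasi-\'etale cover with group $G$. The functions on $X'\times X'$ that are invariant under the diagonal action of $G$ define elements of $\sA_{X,x}$. They form a $P$-submodule of rank $|G|$. By Proposition \ref{prop:finite}, the order of $G$ is bounded. So $\pi(X,x)$ has a smallest subgroup of finite index, and we take for $X'$ the corresponding cover.

Replacing $X$ by $X'$, we may assume that $\pi:=\pi(X,x)$ has no proper subgroup of finite index. We have to show that $\sA_{X,x}=P$. By Proposition \ref{prop:finite}, the domain $\sA_{X,x}$ is the local ring of a reduced and irreducible germ $W$, which is finite and surjective over $X\times X$.

A vector field on $(X,x)$ acts on $\sA_{X,x}$ by derivation in either variable. So the corresponding vector fields on $X\times X$ lift to $W$. Finitely many of them generate the tangent bundle of $U_\reg\times U_\reg$, for a small neighbourhood $U$ of $x$. Their flows show that $W$ is locally trivial over this set. Since $W$ is reduced and irreducible, it is a connected finite \'etale cover there. The group $\pi\times\pi$ has no proper subgroup of finite index, so this cover has degree one. As $P$ is normal, we obtain $\sA_{X,x}=P$.
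\end{proof}

\subsection{Product charts}

In the rest of this section and in Section \ref{section:continuation}, the space $X$ and the splitting are as in Theorem \ref{thm:main}. For $x\in X$ we denote by $(X',x')$ the cover constructed above. It dominates every quasi-\'etale cover of $(X,x)$.

\begin{proposition}\label{prop:local-product}
The germ $(X',x')$ is a product $U_1\times U_2$ of normal germs, such that $V_i$ lifts to $p_{U_i}^*T_{U_i}$.
\end{proposition}

\begin{proof}
We keep the notation $V_i$ on $X'$. By the Frobenius theorem, $X'_\reg$ has local coordinates $y=(y_1,y_2)$ in which $V_i$ is spanned by the $y_i$-directions. The map $m(y,y'):=(y_1,y'_2)$ does not depend on these coordinates, so it is defined near the diagonal of $X'_\reg$. Embed $X'$ in an affine space and apply Theorem \ref{thm:diagonal} to the components of $m$. We obtain a holomorphic germ $m:X'\times X'\to X'$. By the identity theorem it satisfies
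$$
m(y,y)=y,\qquad m(m(y,y'),y'')=m(y,y'')=m(y,m(y',y'')).
$$
For the same reason it is constant along $V_2$ in the first variable and along $V_1$ in the second.

Thus $r_1:=m(\cdot,x')$ and $r_2:=m(x',\cdot)$ are retractions onto their fixed loci $U_1$ and $U_2$. The identities show that $(r_1,r_2):X'\to U_1\times U_2$ and $m:U_1\times U_2\to X'$ are inverse to each other. In particular the $U_i$ are normal. Since $r_{3-i}$ is constant along $V_i$, we have $V_i\subset p_{U_i}^*T_{U_i}$. Equality holds because $T_{X'}=V_1\oplus V_2$.
\end{proof}

The covers $X'$ attached to nearby points need not be locally isomorphic. We obtain a compatible system by removing the ramification that comes from one factor alone.

\begin{definition}\label{defn:chart}
Let $S_1$ and $S_2$ be normal spaces. A germ $F:(S_1\times S_2,s)\to(X,x)$ is a chart germ over $x$ if
\begin{enumerate}[(a)]
\item it is a Galois quasi-\'etale cover;
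\item $V_i$ lifts to $p_{S_i}^*T_{S_i}$ for $i=1,2$;
\item the Galois group has no non-trivial element of the form $(g,\id)$ or $(\id,g)$.
\end{enumerate}
A chart is a holomorphic map from an open subset of $S_1\times S_2$ to $X$, all of whose germs are chart germs.
\end{definition}

A finite surjective map between products of normal germs that respects the two foliations is a product map. So by (b) the Galois group $H$ acts by product automorphisms. A chart germ over $x$ is therefore represented by a quotient map
$$
\Phi:U_1\times U_2\to(U_1\times U_2)/H=O\subset X,
$$
where the $U_i$ are small and connected and $\Phi^{-1}(x)$ is a single point. By (c) the group $H$ acts faithfully on each $U_i$. Hence every germ of $\Phi$ satisfies (c), and $\Phi$ is a chart. We call it a \emph{standard chart} centred at $x$. Every local isomorphism of $U_1\times U_2$ over $O$ is locally given by an element of $H$.

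\begin{lemma}\label{lemma:unique}
Over every point $x\in X$ there is a chart germ. It is unique up to composition with a product $(a,b)$ of isomorphisms of germs.
\end{lemma}

\begin{proof}
Write $X'=U_1\times U_2$, and let $G\subset\Aut(U_1)\times\Aut(U_2)$ be the Galois group of $X'$ over $X$. Let $G_i\subset G$ be the normal subgroup of elements acting trivially on $U_{3-i}$. Then $U_1/G_1\times U_2/G_2\to X$ satisfies (a) and (b). Suppose that $(g_1,g_2)\in G$ acts trivially on $U_1/G_1$. Then $(g_1,\id)\in G_1$, hence $(\id,g_2)\in G_2$. This and the symmetric argument give (c).

Conversely, let $S_1\times S_2=X'/K\to X$ be a chart germ. The quotient map $X'\to S_1\times S_2$ is a product map, so $K=K_1\times K_2$ with $K_i\subset G_i$. The group $G_i/K_i$ acts on the factor $S_i$ only, so it is trivial by (c). Thus $S_i\simeq U_i/G_i$.
\end{proof}

\begin{lemma}\label{lemma:metric}
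Let $\omega_X$ be a K\"ahler form on $X$. One can choose a K\"ahler form $\omega_F\geq F^*\omega_X$ on the domain of every chart $F$, compatibly with local isomorphisms of charts. Moreover there is a constant $\kappa$ with the following property. Let $\theta$ be the pull-back of some $\omega_F$ by a holomorphic product map $(z,w)\mapsto(a(z),b(w))$ defined on an open subset of $\C^2$. Then
\begin{equation}\label{eqn:angle}
|\partial_z+\partial_w|_\theta\leq\kappa\,|\partial_z-\partial_w|_\theta .
\end{equation}
\end{lemma}

\begin{proof}
Cover $X$ by the images $O_j$ of finitely many standard charts. On the domain of each chart, choose an invariant smooth strictly plurisubharmonic function with values in $[0,1]$. It descends to a function $\psi_j$ on $O_j$. By Lemma \ref{lemma:unique}, the pull-back of $\psi_j$ by any chart is smooth and strictly plurisubharmonic.

Choose smooth functions $\chi_j\geq0$ with compact support in $O_j$ such that $\max_j\chi_j=4$ on $X$. Choose $K$ such that all the forms $K\omega_X+dd^c\chi_j$ are K\"ahler. Let $\varphi$ be the regularised maximum, with parameter one, of the functions $\chi_j+\psi_j$ \cite[I, Lemma 5.18]{Dem}. The $j$-th function does not contribute outside the support of $\chi_j$, so $\varphi$ is well defined. The local potentials of $KF^*\omega_X+dd^c(\varphi\circ F)$ are regularised maxima of smooth strictly plurisubharmonic functions. Thus we can take
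$$
\omega_F:=(K+1)F^*\omega_X+dd^c(\varphi\circ F).
$$
Locally $\omega_F$ is comparable with the Euclidean form of a product embedding in $\C^{N_1}\times\C^{N_2}$. For the Euclidean form \eqref{eqn:angle} holds with $\kappa=1$. We conclude by the compactness of $X$ and Lemma \ref{lemma:unique}.
\end{proof}

\section{Analytic continuation of charts}\label{section:continuation}

In this section we show that a chart which can be continued along a disc in each factor can be continued along the product of the two discs.

\subsection{A continuity principle}

Let $S_1$ and $S_2$ be normal spaces. The chart germs at the points of $S_1\times S_2$ form a sheaf of sets, whose \'etal\'e space is Hausdorff by the identity theorem. Given a continuous map $K\to S_1\times S_2$, a \emph{section over $K$} is a continuous lift of this map to the \'etal\'e space. The usual rules of analytic continuation apply:
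\begin{itemize}
\item two sections over a connected set that agree at one point are equal;
\item a section over a compact subset of a manifold extends to a neighbourhood;
\item continuation along a path depends continuously on the path and on the initial germ.
\end{itemize}

Fix holomorphic maps $\alpha:\D\to S_1$ and $\beta:\D\to S_2$. We consider sections $\sigma$ over subsets of $\D^2$, mapped to $S_1\times S_2$ by $\alpha\times\beta$. We denote by $f(z,w)\in X$ the value of the germ $\sigma(z,w)$ at $(\alpha(z),\beta(w))$. If $\sigma$ is defined on an open set, then $f$ is holomorphic. Moreover the forms of Lemma \ref{lemma:metric} pull back to a smooth closed $(1,1)$-form $\theta\geq f^*\omega_X$.

We call \emph{oblique coordinates} any affine coordinates $(t,s)$ on $\C^2$ of the form
$$
z=z_0+c_1(t+s),\qquad w=w_0+c_2(t-s),\qquad c_1c_2\neq0 .
$$
After rescaling $z$ and $w$, inequality \eqref{eqn:angle} reads $|\partial_t|_\theta\leq\kappa|\partial_s|_\theta$.

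\begin{lemma}\label{lemma:small-disc}
Let $\Phi:U_1\times U_2\to O$ be a standard chart with group $H$. Let $D=\{t=t_0,\ |s-s_0|<r\}\subset\D^2$ be a disc in oblique coordinates, and let $\sigma$ be a section over $D$ such that $f(D)\subset O$. Then
$$
\sigma(z,w)=\Phi\circ(a_z,b_w),
$$
where $a_z:(S_1,\alpha(z))\to U_1$ and $b_w:(S_2,\beta(w))\to U_2$ are germs of isomorphisms depending continuously on $z\in p_1(D)$ and $w\in p_2(D)$. In particular $\sigma$ extends to $p_1(D)\times p_2(D)$, which contains the set $\{|t-t_0|+|s-s_0|<r\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:unique}, every germ of $\sigma$ can be written as $\Phi\circ(a,b)$, and $H$ acts simply transitively on the possible choices. These choices form a covering space of $D$, which has a continuous section. The projections $p_1$ and $p_2$ are injective on $D$, so we can regard $a$ as a function of $z$ and $b$ as a function of $w$. The formula then defines the extension.
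\end{proof}

\begin{proposition}\label{prop:continuity}
Let $(t,s)$ be oblique coordinates. Let $I=[t_0,t_1]$ be a real interval and $D\subset\C$ a closed disc such that $I\times D\subset\D^2$. Then every section $\sigma$ over $(\{t_0\}\times D)\cup(I\times\partial D)$ extends to $I\times D$.
\end{proposition}

\begin{proof}
All the extensions below agree, by uniqueness of continuation along the segments $I\times\{s\}$. The set of $t\in I$ such that $\sigma$ extends to $[t_0,t]\times D$ is open in $I$. After translating $t$, it is thus enough to assume that $0\in(t_0,t_1]$ and that $\sigma$ is defined on $[t_0,0)\times D$, and to extend it to the interior points of $\{0\}\times D$.

The map $f$ is holomorphic near the compact set $I\times\partial D$. By Stokes' theorem the $\omega_X$-areas of the discs $f(t,\cdot)$ are bounded for $t<0$. By Lemma \ref{lemma:bishop} there is a sequence $t_k\nearrow0$ such that $f(t_k,\cdot)$ converges, in the interior of $D$ and outside a discrete set $\Sigma$, to a holomorphic map $g$. Let $s_0$ be an interior point of $D$, and let $\Phi:U_1\times U_2\to O$ be a standard chart centred at $g(s_0)$.

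{\em 1st case: $s_0\notin\Sigma$.}
For large $k$, the map $f(t_k,\cdot)$ sends a disc of fixed radius around $s_0$ into $O$. By Lemma \ref{lemma:small-disc}, the section $\sigma$ extends to a neighbourhood of $(0,s_0)$. We have $f(0,s_0)=g(s_0)$.

{\em 2nd case: $s_0\in\Sigma$.}
We may assume that $s_0=0$. Choose $\varepsilon>0$ such that $\{|s|\leq2\varepsilon\}$ lies in the interior of $D$, contains no other point of $\Sigma$, and is mapped into $O$ by $g$. By the first case, $\sigma$ is defined on $\{t=0,\ 0<|s|<2\varepsilon\}$. Applying Lemma \ref{lemma:small-disc} locally on this punctured disc, we can write $\sigma=\Phi\circ(a,b)$ there. Now $a$ is a possibly multivalued function of $t+s$, defined for $0<|t+s|<2\varepsilon$. Similarly $b$ is a possibly multivalued function of $t-s$, defined for $0<|t-s|<2\varepsilon$. Since $\Phi$ is proper, the target points of the germs $a$ and $b$ stay in compact sets $K_1\subset U_1$ and $K_2\subset U_2$.

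Choose $t\in(-\varepsilon,0)$ so close to zero that $\sigma$ agrees at $(t,\varepsilon)$ with a branch of $\Phi\circ(a,b)$. Consider the disc $D'=\{t\}\times\{|s|\leq\varepsilon\}$. The chosen branch can be continued along every path in $D'$ that avoids the two points $s=\pm t$. It remains equal to $\sigma$ along such a path. Hence $f$ maps $D'$ minus two points into $\Phi(K_1\times K_2)$, and by continuity $f(D')\subset O$. Since $|t|<\varepsilon$, Lemma \ref{lemma:small-disc} applied to the interior of $D'$ extends $\sigma$ to a neighbourhood of $(0,0)$.
\end{proof}

\subsection{Filling the bidisc}

For an integer $N\geq1$ and $0<c<1$, consider the convex domain
$$
\Omega_{N,c}:=\{|z|^{2N}+|w|^{2N}<c\}\Subset\D^2 .
$$
The next lemma is the analogue for charts of the boundary extension in \cite[Sect.4]{OAI26a}.

\begin{lemma}\label{lemma:boundary}
Let $\sigma$ be a section over $\Omega=\Omega_{N,c}$, and let $p\in\partial\Omega$ be a point that does not lie on a coordinate axis. Then $\sigma$ extends to the union of $\Omega$ and a ball centred at $p$.
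\end{lemma}

\begin{proof}
Both partial derivatives $\partial_z$ and $\partial_w$ of $|z|^{2N}+|w|^{2N}$ are non-zero at $p$. So there are oblique coordinates centred at $p$ in which $\Omega$ is given by
$$
\operatorname{Re}t+O(|t|^2+|s|^2)<0 .
$$
For small $\delta>0$, the disc $D_\delta=\{t=-\delta,\ |s|\leq\delta^{2/3}\}$ is contained in $\Omega$. Let $\nu$ be the outward unit normal to $\partial D_\delta$ in the $s$-plane, and let $J$ be the complex structure. As $\delta$ increases, $\partial D_\delta$ moves with velocity $\frac23\delta^{-1/3}\nu-\partial_{\operatorname{Re}t}$. Since $\theta$ is closed, Stokes' theorem and \eqref{eqn:angle} give
$$
\frac{d}{d\delta}\int_{D_\delta}\theta
=\int_{\partial D_\delta}\theta\big(\tfrac23\delta^{-1/3}\nu-\partial_{\operatorname{Re}t},\,J\nu\big)\,|ds|
\ \geq\ \big(\tfrac23\delta^{-1/3}-\kappa\big)\int_{\partial D_\delta}|\nu|_\theta^2\,|ds| .
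$$
This is non-negative for small $\delta$. So the areas of the $D_\delta$ stay bounded as $\delta\to0$.

Apply Lemma \ref{lemma:bishop} to the maps $\zeta\mapsto f(-\delta,\delta^{2/3}\zeta)$. Along a sequence $\delta\to0$, they converge uniformly near some circle $|\zeta|=r$ with $0<r<1$. Set $D:=\{|s|\leq r\delta^{2/3}\}$. A disc of radius $2\delta$ in the coordinate $s$ has radius $2\delta^{1/3}$ in the coordinate $\zeta$. So for $\delta$ small in our sequence, $f(-\delta,\cdot)$ maps each disc of radius $2\delta$ centred on $\partial D$ into the image of a standard chart.

By Lemma \ref{lemma:small-disc}, the restriction of $\sigma$ to $\{-\delta\}\times D$ extends over $[-\delta,0]\times\partial D$. By Proposition \ref{prop:continuity} it extends over $[-\delta,0]\times D$, a set which contains $p$. The germ obtained at $p$ defines a section over a ball centred at $p$. This section agrees with $\sigma$ at the points of $[-\delta,0)\times\{0\}\subset\Omega$ close to $p$. Hence it agrees with $\sigma$ on the convex intersection of the ball with $\Omega$.
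\end{proof}

\begin{proposition}\label{prop:bidisc}
Every section $\sigma$ over $(\D\times\{0\})\cup(\{0\}\times\D)$ extends to $\D^2$.
\end{proposition}

\begin{proof}
Fix $N$. The germ $\sigma(0,0)$ extends to a section over $\Omega_{N,c}$ for small $c$. Suppose that the supremum $c$ of such values is less than one. Then we have a section over $\Omega=\Omega_{N,c}$, and it agrees with $\sigma$ on the axes.

This section extends to a ball around each point of $\partial\Omega$. On the axes we use $\sigma$, and elsewhere we use Lemma \ref{lemma:boundary}. If two of these balls meet, their intersection is convex and meets $\Omega$, so the extensions agree. We obtain a section over a neighbourhood of $\overline\Omega$, which contradicts the choice of $c$.

Thus the germ extends to every $\Omega_{N,c}$. These convex domains contain the origin and cover $\D^2$, so the extensions glue.
\end{proof}

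\section{Proofs of the main results}\label{section:proofs}

We first construct the candidates for the factors. They play the role of the holonomy covers of the leaves, including their singular points.

Let $X$ be as in Theorem \ref{thm:main}, and let $(T,o)$ be a normal germ. Denote by $\sL_1(T,o)$ the set of chart germs $F:(S,s)\times(T,o)\to X$, where we identify $F$ with $F\circ(a,\id)$ for every isomorphism of germs $a$. We define $\sL_2(T,o)$ in the same way, with the two factors exchanged.

\begin{lemma}\label{lemma:leaves}
The set $\sL_1(T,o)$ is a normal Hausdorff complex space, possibly empty or disconnected, and there is a tautological section over $\sL_1(T,o)\times\{o\}$. If $S$ is normal and $\sigma$ is a section over $S\times\{o\}\subset S\times T$, then the classifying map
$$
S\to\sL_1(T,o),\qquad s\mapsto[\sigma(s,o)]
$$
is a local isomorphism. It pulls back the tautological section to $\sigma$.
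\end{lemma}

\begin{proof}
Let $\Phi:U_1\times U_2\to O$ be a standard chart with group $H$, and let $b$ be an isomorphism of $(T,o)$ onto a germ of $U_2$. The germs of $\Phi\circ(\id,b)$ define a map $\iota_{\Phi,b}:U_1\to\sL_1(T,o)$. It is injective, because $H$ contains no non-trivial element of the form $(a,\id)$. The images of these maps cover $\sL_1(T,o)$.

By Definition \ref{defn:chart}(c), the isomorphism $a$ relating two equivalent chart germs is unique. It gives the transition map between the corresponding maps $\iota$. This defines the complex structure and the tautological section, and it proves the assertions on classifying maps.

It remains to check that the space is Hausdorff. The natural map to $X$ is continuous, so we only have to separate points over the same $x\in X$. By Lemma \ref{lemma:unique}, two such points are the images of the centre of $U_1$ under $\iota_{\Phi,b}$ and $\iota_{\Phi,b'}$, with $\Phi$ centred at $x$. Suppose that the images of these two maps meet. Then $b'=h_2\circ b$ for some $(h_1,h_2)\in H$. Hence $\Phi\circ(\id,b')=\Phi\circ(h_1^{-1},b)$, and the two points coincide.
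\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F:X_1\times X_2\to X$ be a chart, with $X_1$ and $X_2$ connected and simply connected. We say that $F$ is \emph{complete at} $(y_1,y_2)$ if the two classifying maps
$$
X_1\to\sL_1(X_2,y_2),\qquad X_2\to\sL_2(X_1,y_1)
$$
are universal coverings of connected components.

{\em Step 1. Every chart germ extends to a chart that is complete at the base point.}
Let $(S_1,s_1)\times(S_2,s_2)\to X$ be a chart germ. It defines a point of $\sL_1(S_2,s_2)$ and a point of $\sL_2(S_1,s_1)$. Let $(X_1,p)$ and $(X_2,q)$ be the pointed universal covers of the components through these points. Then $(X_1,p)\simeq(S_1,s_1)$ and $(X_2,q)\simeq(S_2,s_2)$ as germs. The tautological sections give a section $\sigma$ over
$$
(X_1\times\{q\})\cup(\{p\}\times X_2).
$$
We show that $\sigma$ extends to $X_1\times X_2$. We will use that any two points of a connected complex space are joined by a chain of holomorphic discs.

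Let $Y_2\subset X_2$ be the set of points $y$ such that $\sigma(p,y)$ extends to a section over $X_1\times\{y\}$. It contains $q$. Let $\beta:\D\to X_2$ be a disc with $\beta(0)\in Y_2$, and let $\sigma'$ be the corresponding section over $X_1\times\{\beta(0)\}$. Let $Y_1\subset X_1$ be the set of points $y_1$ such that $\sigma'(y_1,\beta(0))$ can be continued over the whole disc $w\mapsto(y_1,\beta(w))$. It contains $p$. By Proposition \ref{prop:bidisc}, every holomorphic disc in $X_1$ that meets $Y_1$ is contained in $Y_1$. Hence $Y_1=X_1$.

For fixed $w\in\D$, the germ obtained at $(y_1,\beta(w))$ depends continuously on $y_1$. Thus $\beta(w)\in Y_2$. So every disc that meets $Y_2$ is contained in $Y_2$, and $Y_2=X_2$. The section over $X_1\times\{y\}$ is obtained from $\sigma(p,y)$ by continuation along paths, so it depends continuously on $y$. We get a section over $X_1\times X_2$, that is a chart $F:X_1\times X_2\to X$. By construction it is complete at $(p,q)$.

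{\em Step 2. A chart that is complete at one point is complete at every point.}
Assume that $F$ is complete at $(p,q)$. By symmetry it suffices to show that it is complete at $(p,y)$, for every $y\in X_2$. The condition on $X_2$ is the same at both points.

Apply Step 1 to the germ of $F$ at $(p,y)$. The second factor produced by this construction is again $X_2$. So we obtain a chart $F':X_1'\times X_2\to X$ that is complete at a point $(p',y)$. We also obtain an identification of germs $(X'_1,p')=(X_1,p)$, under which $F'$ and $F$ have the same germs along $\{p\}\times X_2$.

The classifying map $X_1\to\sL_1(X_2,y)$ of $F$ lifts to a pointed map $u:X_1\to X_1'$. The classifying map $X'_1\to\sL_1(X_2,q)$ of $F'$ lifts to a pointed map $u':X'_1\to X_1$. Both are the identity near the base point. By the identity theorem they are inverse to each other. Hence $F$ is complete at $(p,y)$.

{\em Step 3. A complete chart is a quotient map.}
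Let $F:X_1\times X_2\to X$ be complete at every point. Its image is open. Let $\Phi:U_1\times U_2\to O$ be a standard chart such that $\Phi(u_1,u_2)=F(y_1,y_2)$, and identify the two germs by Lemma \ref{lemma:unique}. The classifying map sends the connected space $U_1$ into the component of $\sL_1(X_2,y_2)$ that is covered by $X_1$. So $\Phi(U_1\times\{u_2\})$ lies in the image of $F$. Repeating the argument in the second direction, we see that $O$ lies in the image. Thus the image is also closed, and $F$ is surjective.

Let $\Gamma$ be the group of all $g\in\Aut(X_1)\times\Aut(X_2)$ such that $F\circ g=F$. Let $(a,b)$ be a germ of a product isomorphism from $(y_1,y_2)$ to $(y'_1,y'_2)$ such that $F\circ(a,b)=F$. Then $b$ identifies $\sL_1(X_2,y_2)$ with $\sL_1(X_2,y'_2)$. By completeness, this identification lifts to an automorphism of $X_1$ that extends $a$. In the same way $b$ extends to an automorphism of $X_2$. So $(a,b)$ is the germ of an element of $\Gamma$. By Lemma \ref{lemma:unique}, the fibres of $F$ are therefore the orbits of $\Gamma$.

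Every point has a neighbourhood $W$ on which $F$ is a standard chart. Its finite group $H$ is contained in $\Gamma$, by what we have just seen. If $g\in\Gamma$ satisfies $g(W)\cap W\neq\emptyset$, then $g$ agrees on an open set with an element of $H$, so $g\in H$. Points in different orbits have neighbourhoods with disjoint images in $X$. Hence the action is properly discontinuous, and $F$ induces an isomorphism $(X_1\times X_2)/\Gamma\simeq X$. By Definition \ref{defn:chart}, the action is free in codimension one and $V_i$ lifts to $p_{X_i}^*T_{X_i}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The preimage of $X_\reg$ in $X_1\times X_2$ is connected. By purity it is an \'etale Galois cover of $X_\reg$ with group $\Gamma$. So $\Gamma$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psef}]
We only have to show that the $V_i$ are integrable. For this we may replace $X$ by a small $\Q$-factorialisation. Let $Y\to X$ be a log resolution with reduced exceptional divisor $E$. Since $X$ is klt, the divisor $K_Y+E$ is pseudoeffective. By \cite[Thm.1.3]{CP19}, every torsion-free quotient of $\Omega_Y(\log E)$ has pseudoeffective determinant. We apply this to the quotient defined by $V_i^*$ and push forward to $X$. It follows that $\det V_i^*$ is pseudoeffective.

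The inclusion $\det V_i^*\subset\Omega_X^{[\rk V_i]}$ is a reflexive form with values in $\det V_i$, and its kernel is $V_{3-i}$. By \cite{CH24}, on a compact K\"ahler klt space the kernel of a reflexive form with values in the dual of a pseudoeffective $\Q$-line bundle is integrable. Thus Theorem \ref{thm:main} applies.
\end{proof}

Our last example shows that the results do not extend to log canonical spaces.

\begin{example}\label{example:lc}
Let $X$ be the Baily--Borel compactification of the quotient of $\D\times\D$ by a torsion-free Hilbert modular group. It is a normal projective surface with ample canonical divisor. Its singular points are cusps, so they are log canonical but not rational. The two tautological foliations split the tangent bundle of $X_\reg$, and by reflexivity they split $T_X$. If the conclusion of Theorem \ref{thm:main} held, the factors $X_i$ would be normal curves, hence smooth. Then $X$ would have quotient singularities, which are rational. This is a contradiction.
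\end{example}

\end{document}
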